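\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\newcommand{\pl}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}

\title{\bf The limit of the Yang-Mills flow on non-compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a compact K\"ahler manifold, the Yang-Mills flow on a holomorphic bundle $E$ is known to converge to $Gr(E)^{**}$, the double dual of the graded Harder-Narasimhan-Seshadri sheaf. We prove this over every parabolic K\"ahler manifold, for every initial metric with integrable mean curvature, and we identify the bubbling set and its multiplicities. The manifold may be incomplete, and its volume and the Yang-Mills energy may be infinite. On a non-parabolic manifold the flow converges on $E$ itself, so the limit is determined over every K\"ahler manifold.
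\end{abstract}

\section{Introduction}

This paper identifies the limit of the Yang-Mills flow on a holomorphic vector bundle $E$ when the base is not compact. In the compact K\"ahler case, Bando and Siu \cite{BS} conjectured that the limit is the double dual of the graded sheaf of a Harder-Narasimhan-Seshadri filtration of $E$. On curves this is a theorem of Daskalopoulos \cite{Da}. It was proved on surfaces by Daskalopoulos and Wentworth \cite{DW}, for semi-stable bundles in all dimensions by Jacob \cite{J1}, and for all bundles by Jacob \cite{J2} and Sibley \cite{Sb}. Sibley and Wentworth \cite{SW} then determined the bubbling set and its multiplicities.

The identification of the limit has since been extended to reflexive sheaves by Li, Zhang and Zhang \cite{LZZ}, to reflexive Higgs sheaves by Jiang and Zhang \cite{JZ}, to compact Gauduchon astheno-K\"ahler manifolds by Chen, Li, Zhang and Zhang \cite{CLZZ}, and to adapted currents in nef and big classes by Jinnouchi \cite{Ji}. These results concern compact spaces, and they rest on an energy bound and Uhlenbeck compactness. The non-compact theory, which goes back to Simpson \cite{Si} (see also \cite{NR,Mo}), has been directed at the existence of Hermitian-Einstein metrics. Our subject is what the flow does when there is no such metric.

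Let $(X,\omega)$ be a connected K\"ahler manifold of dimension $n$. More generally we allow $\omega$ to be Gauduchon, $\pl\db\omega^{n-1}=0$. Functions are integrated against $dV=\omega^n/n!$. Put $L=i\Lambda\pl\db$, and let $e^{tL}$ be its minimal heat semigroup. The manifold is \emph{parabolic} if every function which is bounded above and satisfies $Lu\ge0$ is constant. Compact manifolds are parabolic. So are complete K\"ahler manifolds of at most quadratic volume growth \cite{Gr}, such as those of finite volume or with cylindrical ends. Removing an analytic subset preserves parabolicity.

The mean curvature of a metric $H$ on $E$ is $K_H=i\Lambda F_H$. Fix a smooth metric $H_0$ with $\int_X|K_{H_0}|<\infty$. We study the Donaldson heat flow
\begin{equation}\label{flow}
H_t^{-1}\dot H_t=-K_t,\qquad K_t:=K_{H_t}.
\end{equation}
For K\"ahler $\omega$, the Chern connections $A_t$ of $H_t$ solve the Yang-Mills flow, up to gauge and a constant rescaling of time \cite{D1}. We show in Proposition \ref{exist} that \eqref{flow} has exactly one solution on $[0,\infty)$ with $|K_t|\le e^{tL}|K_0|$, and ``the flow'' always means this solution.

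Let $S\subset E$ be a saturated subsheaf, with $H_0$-orthogonal projection $\pi$. Following \cite{Si}, its degree is
\begin{equation}\label{CW}
\deg S=\int_X\tr K_{H_0|_S}=\int_X\big(\tr(\pi K_0)-|\db\pi|^2\big)\in[-\infty,\infty).
\end{equation}
Slopes and stability are defined from this degree in the usual way. We will see that over a parabolic manifold there is always a filtration by saturated subsheaves of finite degree
\begin{equation}\label{HNS}
0=E_0\subset E_1\subset\cdots\subset E_p=E
\end{equation}
whose quotients $Q_a=E_a/E_{a-1}$ are stable, with slopes $\mu_1\ge\cdots\ge\mu_p$. For any such filtration set
\[
Gr(E)=\bigoplus_aQ_a,\qquad |\mu|^2=\sum_a\rk(Q_a)\mu_a^2 .
\]
Let $Z$ be the set where $Gr(E)$ is not locally free. It is analytic of codimension at least two. If $W$ is a component of $Z$ of codimension two, let $m_W$ be the generic length of $Gr(E)^{**}/Gr(E)$ along $W$.

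\begin{theorem}\label{main}
Let $X$ be a parabolic K\"ahler or Gauduchon manifold, and let $(E,H_0)$ be a Hermitian holomorphic bundle with integrable mean curvature. Then the following hold along the flow.
\begin{enumerate}
\item[(i)] $\int_X|K_t|$ decreases to $|\mu|$.
\item[(ii)] Every sequence of times tending to infinity has a subsequence $t_j$ such that $A_{t_j}$ converges in $C^\infty_{loc}(X\setminus Z)$, modulo unitary isomorphisms, to the Chern connection $A_\infty$ of a metric $\bigoplus H^a_\infty$ on $Gr(E)$ with
\[
K_{H^a_\infty}=\frac{\mu_a}{\Vol(X)}\,I\qquad(=0\ \text{ if }\Vol(X)=\infty).
\]
In particular the limiting bundle extends over $X$ as the reflexive sheaf $Gr(E)^{**}$. If the volume is finite, no subsequence is needed.
\item[(iii)] For every open set $U$ meeting $Z$ we have $\sup_U|F_{A_t}|\to\infty$. On each compact subset of $X$ the Yang-Mills energy is bounded uniformly in $t$. If $\omega$ is K\"ahler, then as measures on $X$
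\[
|F_{A_{t_j}}|^2dV\ \rightharpoonup\ |F_{A_\infty}|^2dV+8\pi^2\sum_Wm_W\,\mathcal H^{2n-4}|_W .
\]
\end{enumerate}
\end{theorem}

The main theorem of \cite{J1} is the case where $X$ is compact K\"ahler and $E$ is semi-stable. We assume no Sobolev inequality, no bound on the geometry of $X$, and nothing about the full curvature of $H_0$. For compact non-K\"ahler $X$, the energy bound in (iii) answers a question raised in the introduction of \cite{CLZZ}.

Parabolicity is exactly the condition under which the flow breaks up the bundle. If $X$ is not parabolic, then $H_t$ converges to a metric on $E$ itself (Proposition \ref{exist}), and (ii) can fail. For example, take a non-split extension of $\mathcal O(-2,1)$ by $\mathcal O(2,-1)$ on $\mathbf P^1\times\mathbf P^1$ with its symmetric metric, and remove a small closed ball. By Hartogs' theorem $E$ is still not isomorphic to $Gr(E)$.

One application removes both nefness and adaptedness from the identification of the limit in \cite{Ji}.

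\begin{corollary}\label{cor}
Let $(E,H_0)$ be a smooth Hermitian holomorphic bundle over a compact K\"ahler manifold $M$. Let $T$ be any closed positive $(1,1)$-current which is a smooth K\"ahler form on the complement $X$ of a proper analytic subset $D$. Then $(X,T)$ is parabolic of finite volume, and Theorem \ref{main} applies. The filtration \eqref{HNS} extends to a filtration by coherent subsheaves on $M$. For a saturated subsheaf $S$ on $M$,
\[
\deg S=\frac{2\pi}{(n-1)!}\,c_1(S')\cdot\{\langle(\nu^*T)^{n-1}\rangle\},
\]
where $\nu$ is a sequence of blow-ups on which $S$ becomes a subbundle $S'\subset\nu^*E$, and $\langle\cdot\rangle$ is the non-pluripolar product.
\end{corollary}

Let us outline the argument. Uhlenbeck compactness is not available, so we construct the isomorphism first and deduce the curvature bounds from it. Part (i) comes from comparing the speed of the flow in $L^1$ with its rate of escape, by means of a ratio ergodic theorem. It implies that the second fundamental forms of \eqref{HNS} tend to zero in $L^2$, and that the rescaled metrics on the $Q_a$ converge in measure.

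As in \cite{D1,DW,J1}, we then take limits of normalized holomorphic maps. The new ingredient is their source. It is a single auxiliary bundle $P$, modelled on a projective cover, which has as many maps to $E$ as to $Gr(E)$. An orthonormal basis of maps $P\to E$ must therefore converge to a basis of maps $P\to Gr(E)$. This produces holomorphic frames of $E$ in which $H_t$ is bounded above and below. Orthonormal bases of sections are used in a related way in \cite{CS}.

Section 2 contains the potential theory, the filtration \eqref{HNS} and the construction of the flow. In Section 3 we prove (i) and study the stable quotients. Section 4 proves (ii), and Section 5 proves (iii) and Corollary \ref{cor}.

\section{Background}

Endomorphisms carry the Hilbert-Schmidt norm, $\|\cdot\|_1$ is the norm of $L^1(X)$, and differential inequalities are meant in the sense of distributions. The Gauduchon condition says that the formal adjoint of $L$ satisfies $L^*1=0$. In the K\"ahler case $L^*=L$.

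Let $\Omega_k$ be an exhaustion of $X$ by relatively compact smooth domains, with $\Omega_k=X$ if $X$ is compact. Fix $\vp\in C_c^\infty(X)$ with $\vp\ge0$ and $\int\vp=1$. Let $G_k$ be the inverse of $\vp-L$ on $\Omega_k$ with zero boundary values. For $f\ge0$ let $Gf$ be the increasing limit of $G_kf$, and define $G^*$ in the same way from $L^*$.

We call a function $u$ \emph{dominated} if $u\le Gf$ almost everywhere for some non-negative $f\in L^1$. This does not depend on $\vp$, since the operator $G'$ of another choice $\vp'$ satisfies $Gf\le G'(f+\vp'Gf)$, and $Gf\in L^1_{loc}$ by the next lemma.

\begin{lemma}\label{pot}
Let $X$ be parabolic.
\begin{enumerate}
\item[(a)] $G\vp=G^*\vp=1$. The map $G:L^1\to L^1_{loc}$ is compact, $(\vp-L)Gf=f$, and $\int\vp\,Gf=\int f$.
\item[(b)] Let $u\in L^1_{loc}$ be dominated, and let $Lu\ge-k$ with $k\in L^1_{loc}$ and $k_+\in L^1$. Then $k\in L^1$,
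\[
u\le G(\vp u+k),\qquad\text{and}\qquad\int_X k\ge0 .
\]
If $\int k=0$, then $Lu=-k$ and $-u$ is dominated.
\item[(c)] For $f\in L^1$ with $\int f=0$ there is a unique $u=:L^{-1}f$ such that $Lu=f$, $\int\vp u=0$, and $|u|$ is dominated. The map $L^{-1}$ is compact from $L^1$ to $L^1_{loc}$.
\item[(d)] The complement of a proper analytic subset disjoint from $\supp\vp$ is parabolic, and has the same operator $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $v=1-G\vp$ takes values in $[0,1]$ and satisfies $Lv=\vp v\ge0$. So it is constant, and hence zero. Next, $G^*\vp\le1$ and $\int\vp\,G^*\vp=\int\vp\,G\vp=1$, so $G^*\vp=1$ by the strong maximum principle.

For $0\le\chi\in C_c^\infty$ we have $\int\vp\,G_k^*\chi\le\int\chi$. By Harnack's inequality $G_k^*\chi$ is locally bounded uniformly in $k$, and its maximum is attained on $\supp\chi$. Thus $G^*\chi$ is bounded, and $G:L^1\to L^1_{loc}$ is continuous. It is compact by interior elliptic estimates.

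(b) We first show that $q\ge0$ and $(\vp-L)q\ge f\ge0$ imply $q\ge Gf$. Let $\eta=G_k^*\chi$, and let $\theta$ be smooth and convex, zero near $0$, with $0\le\theta'\le1$. Then $\theta(\eta)$ has compact support, and $(\vp-L^*)\theta(\eta)\le\chi$ because $\theta(\eta)\le\eta\theta'(\eta)$. So $\int f\theta(\eta)\le\int q\chi$. Let $\theta(x)\to x$ and then $k\to\infty$.

Now suppose $u\le Gf_0$, and apply this to $q=G(f_0+\vp u_++k_+)-u$. We get
\[
u+G(\vp u_-+k_-)\le G(\vp u_++k_+).
\]
Integrating against $\vp$ gives $\int k_-\le\int k_+$. If $\int k=0$, then $G(\vp u+k)-u$ is a non-negative supersolution of $\vp-L$ which vanishes where $\vp>0$. It therefore vanishes identically.

(c) By (b), the problem is equivalent to $u-G(\vp u)=-Gf$ with $\int\vp u=0$. The operator $u\mapsto G(\vp u)$ is compact on $L^1(\vp\,dV)$ and preserves $\int\vp u$. Its fixed points are bounded harmonic functions, hence constants. The Fredholm alternative now applies.

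(d) Analytic sets are removable for subsolutions which are locally bounded above. This gives parabolicity. It also shows that the minimal solution of $(\vp-L)u=\chi$ on the complement is a solution on $X$, so it equals $G\chi$.
\end{proof}

Because of (d), we may discard analytic sets whenever we apply the lemma, after moving $\vp$ off them. By interior estimates, $Gf$ and $L^{-1}f$ are bounded in $C^{1,\alpha}_{loc}$ in terms of $\|f\|_1$ and local bounds for $|f|$.

The heat semigroup has the analogous minimality property. If $q\ge0$ is continuous and $(\pl_t-L)q=\nu\ge0$, then
\begin{equation}\label{min}
q_t\ge e^{tL}q_0+\int_0^te^{(t-\tau)L}d\nu_\tau .
\end{equation}
Call $q$ \emph{controlled} if $q\le\bar q:=e^{tL}f+\int_0^te^{\tau L}f\,d\tau$ for some continuous $0\le f\in L^1$. In that case equality holds in \eqref{min} almost everywhere. Indeed, the difference $c$ of the two sides solves the heat equation with zero initial values, and \eqref{min} applied to $\bar q-c\ge0$ gives $c\le0$.

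The next lemma is a version of the Chacon-Ornstein ratio ergodic theorem.

\begin{lemma}\label{ratio}
Let $X$ be parabolic and $0\le\chi\in C_c^\infty$. Put $g(T)=\int_0^T\!\int\vp\,e^{tL}\vp$ and $\Gamma_T=\int_0^Te^{tL^*}\chi\,dt$.
\begin{enumerate}
\item[(a)] $g(T)\to\infty$. Both $\Gamma_T/g(T)$, locally uniformly, and $\sup\Gamma_T/g(T)$ tend to $\int\chi$. Also $\int e^{tL}f=\int f$ for $f\in L^1$.
\item[(b)] If $z\ge0$ is a continuous controlled supersolution of the heat equation with $z_0=0$, then $\int_0^T\!\int\chi z\le\sup\Gamma_T\cdot\int z_T$.
\item[(c)] Let $v$ be a continuous subsolution with $0\le v_t\le e^{tL}f$, where $f\in L^1$ is continuous. Then $v_t\le e^{(t-t_0)L}v_{t_0}$ for $t\ge t_0$, the integral $\int v_t$ decreases to a limit $m(v)$, and
\[
g(T)^{-1}\int_0^T\!\!\int\chi v\longrightarrow m(v)\int\chi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $u_T=\int_0^Te^{tL}\vp\,dt$ satisfies $Lu_T=e^{TL}\vp-\vp$, which is uniformly bounded. It attains its maximum on $\supp\vp$, as one sees on each $\Omega_k$. If $u_T$ stayed bounded, its limit would be a bounded solution of $Lu=-\varphi$, contradicting parabolicity. So every limit of $u_T/\sup u_T$ is harmonic with an interior maximum equal to $1$, and hence is $1$. It follows that $g\to\infty$ and that $\int\vp\Gamma_T=\int\chi u_T\sim g(T)\int\chi$. The same argument then gives $\Gamma_T/\sup\Gamma_T\to1$.

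Finally $|e^{tL^*}\Gamma_T-\Gamma_T|\le t\sup\chi$. Dividing by $g(T)$ and letting $T\to\infty$ gives $e^{tL^*}1=1$.

(b) Equality in \eqref{min} gives $\int_0^T\!\int\chi z=\int\Gamma_{T-\tau}\,d\nu$. By (a) and \eqref{min}, $\nu(X\times(0,T))\le\int z_T$.

(c) The first two claims follow from \eqref{min} applied to $e^{tL}f-v$. For the solution $e^{(t-t_0)L}v_{t_0}$ the ratio tends to $\int v_{t_0}\int\chi$, by (a) and dominated convergence. By (b), replacing this solution by $v$ changes the ratio asymptotically by at most $(\int v_{t_0}-m(v))\int\chi$. Let $t_0\to\infty$.
\end{proof}

We turn to degrees. A metric is \emph{finite} if its mean curvature is integrable. If $H=H'e^s$, then $d(H',H)=|s|$ is the distance in the symmetric space of metrics on the fiber. We call $H'$ and $H$ \emph{equivalent} if $d(H',H)$ is dominated. A \emph{morphism} of Hermitian holomorphic bundles is a holomorphic map $f$ such that $\log|f|$ is dominated. Morphisms can be composed, and they form vector spaces $\Mor(\cdot,\cdot)$ which depend only on the equivalence classes of the metrics.

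Subsheaves and quotients always carry the induced metrics. By the Gauss-Codazzi equations, a saturated subsheaf of a finite bundle has finite degree exactly when $\db\pi\in L^2$. In that case the subsheaf and its quotient are both finite.

\begin{lemma}\label{deg}
Let $X$ be parabolic.
\begin{enumerate}
\item[(a)] Let $f:A\to B$ be a generically bijective morphism, and suppose $(\tr K_A)_-$ and $(\tr K_B)_+$ are integrable. Then both degrees are finite and $\deg A\le\deg B$. If the degrees are equal, $f$ is an isomorphism and $f^{-1}$ is a morphism.
\item[(b)] Equivalent finite metrics give each saturated subsheaf the same degree.
\item[(c)] A finite bundle $E$ has a filtration \eqref{HNS}. List the slopes of any such filtration with multiplicity, as $\mu_{(1)}\ge\mu_{(2)}\ge\cdots$. Then $\deg S\le\mu_{(1)}+\cdots+\mu_{(\rk S)}$ for every saturated $S\subset E$.
\end{enumerate}
\end{lemma}

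\begin{proof}
For (a), apply Lemma \ref{pot}(b) to $u=\log|\det f|^2$ and $k=\tr K_B-\tr K_A$. In the case of equality, the Poincar\'e-Lelong formula shows that $\det f$ has no zeros, and Cramer's rule bounds $f^{-1}$. Part (b) follows by applying (a) to the identity map.

For (c), let sums of subsheaves be saturated. If $S$ and $S'$ have finite degree, then (a) applied to $S/(S\cap S')\to(S+S')/S'$ gives
\begin{equation}\label{super}
\deg S+\deg S'\le\deg(S\cap S')+\deg(S+S').
\end{equation}
A subsheaf of maximal slope now exists by a known induction on the rank (compare \cite{BC}). If $E$ is not one, choose $S'$ of largest rank with $\mu(S')>\mu(E)$, and let $S''$ have maximal slope in $S'$. For $S\not\subset S'$ we have $\mu(S+S')\le\mu(E)<\mu(S')\le\mu(S'')$, and \eqref{super} gives $\mu(S)\le\mu(S'')$. So $S''$ has maximal slope in $E$.

Take $E_1$ of least rank among the subsheaves of maximal slope, and repeat with $E/E_1$. This gives \eqref{HNS}. By \eqref{super} and stability, each non-zero $(S\cap E_a)/(S\cap E_{a-1})$ has slope at most $\mu_a$, which proves the last claim.
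\end{proof}

Next we record the identity that compares two metrics. For $w>0$ put
\[
\Phi_w(x)=\frac{e^{wx}-1}{x}=\int_0^we^{\theta x}d\theta .
\]
Let $\xi$ be a self-adjoint endomorphism with eigenvalues $\xi_i$, and let $b$ be an endomorphism-valued form. For a function $\Phi$ write $\Phi[\xi](b)=\sum\Phi(\xi_k-\xi_i)|b_{ki}|^2$, where $b_{ki}$ maps the $i$-th eigenvector to the $k$-th. If $H=H'e^s$ and the mean curvatures are $K$ and $K'$, then (see \cite{Si,NZ})
\begin{equation}\label{basic}
\tfrac12L|s|^2=\tr((K'-K)s)+\Phi_1[s](\db s).
\end{equation}
This is $i\Lambda\db$ of the identity $\tr(se^{-s}\pl_{H'}e^s)=\frac12\pl|s|^2$. For $0<\ep\le1$ put $w_\ep=(\ep^2+|s|^2)^{1/2}$. Then
\begin{equation}\label{Lw}
Lw_\ep=\frac{\tr((K'-K)s)}{w_\ep}+q_\ep,\qquad q_\ep=\frac{\Phi_1[s](\db s)-|\db w_\ep|^2}{w_\ep}.
\end{equation}
We always write $w=w_1$ and $\xi=s/w$. With a universal constant $c>0$,
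\begin{equation}\label{q}
q_1\ge\Phi_w[\xi](\db\xi)\ge c|\db\xi|^2,\qquad q_\ep\ge(\mathbf 1_{x\ne0}\Phi_w)[\xi](\db\xi).
\end{equation}
To see this, note that $\db s=w\db\xi$ off the diagonal. The diagonal part $b$ of $\db s$ satisfies $|\db w_\ep|\le|b|$. The diagonal part of $w\db\xi$ is $b-\xi\tr(\xi b)$, whose squared norm is at most $|b|^2-|\db w|^2$.

Suppose $X$ is parabolic and the two metrics are finite and equivalent. Then Lemma \ref{pot} gives, for each compact set $\mathcal K$,
\begin{gather}
\int\frac{\tr(K's)}{w_\ep}+\int q_\ep\le\int\frac{\tr(Ks)}{w_\ep},\label{star}\\
\Big\|w-\int\vp w\Big\|_{L^1(\mathcal K)}\le C_{\mathcal K}\big(\|K\|_1+\|K'\|_1\big).\label{poin}
\end{gather}

We also use the following interior estimate (compare \cite[Proposition 1]{BS}).

\begin{lemma}\label{local}
Suppose that $C^{-1}\le H\le C$ in a holomorphic frame over a ball, and that $|K_H|\le C$. Then $H$ is bounded in $L^q_2$ on smaller balls, for all $q<\infty$. If $H$ solves \eqref{flow} with these bounds on a time interval, all its derivatives are bounded in the interior.
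\end{lemma}

\begin{proof}
By linear theory it suffices to bound $dH$. If this fails, rescaling gives a metric on $\mathbf C^n$ with $K_H=0$, $C^{-1}\le H\le C$ and $dH(0)\ne0$. Since $L\tr H\ge c|dH|^2$, we have $\int_{B_R}|dH|^2\le CR^{2n-2}$. By \eqref{Lw} the distance from $H$ to any translate is subharmonic, and hence so is $|H^{-1}\pl_xH|_H$ for each real direction $x$. The mean value inequality gives $dH(0)=0$, a contradiction.
\end{proof}

The flow is constructed by exhaustion, as in \cite{Si}. The last statement below follows the idea of Ni and Ren \cite{NR}.

\begin{proposition}\label{exist}
Let $X$ be any connected Gauduchon manifold, and let $H_0$ be finite. Then \eqref{flow} has a unique smooth solution on $[0,\infty)$ with $|K_t|\le\kappa_t:=e^{tL}|K_0|$. On compact sets $|K_t|$ is bounded uniformly in $t$. If $X$ is parabolic, each $H_t$ is finite and equivalent to $H_0$. Otherwise $H_t$ converges in $C^\infty_{loc}(X)$ to a metric on $E$ with $K=0$.
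\end{proposition}

\begin{proof}
Letting $\ep\to0$ in \eqref{Lw}, we see that any two solutions satisfy
\begin{equation}\label{contr}
(\pl_t-L)\,d(H_t,H'_t)\le0,\qquad(\pl_t-L)\,d(H_0,H_t)\le|K_0|.
\end{equation}
Solve \eqref{flow} on $\Omega_k$ with initial and boundary values $H_0$ (see \cite{Si,D2}, and \cite{Z} for Hermitian $\omega$). By \eqref{contr} and the maximum principle,
\[
d(H_0,H_t)\le U_t:=\int_0^t\kappa_\tau\,d\tau,\qquad d(H_t,H_{t+\tau})\le e^{tL}U_\tau .
\]
Dividing the second bound by $\tau$ gives $|K_t|\le\kappa_t$. Since $\|\kappa_t\|_1\le\|K_0\|_1$, the function $\kappa$ is locally bounded uniformly in time. Lemma \ref{local} now lets us take $k\to\infty$. The distance between two such solutions is at most $2U_t$, and \eqref{min} applied to $2U-d$ shows that it vanishes.

We have $-LU_t\le|K_0|$, and the same holds on each $\Omega_k$. In the parabolic case this gives $U_t\le G(|K_0|+\vp U_t)$, so $H_t$ is equivalent to $H_0$. If $X$ is not parabolic, then $\int_0^\infty e^{tL^*}\chi\,dt$ is finite \cite{Gr,Ps}, and so bounded by the maximum principle. Hence $U_t$ is bounded in $L^1_{loc}$, and therefore locally bounded, uniformly in $t$. Thus $H_t$ converges, smoothly by Lemma \ref{local}, and the limit has $K=0$.
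\end{proof}

\section{Convergence Results}

From now on $X$ is parabolic. We begin with a local form of the construction of destabilizing subsheaves due to Uhlenbeck-Yau \cite{UY} and Simpson \cite[\S5]{Si}. It uses the regularity theorem of \cite{UY}: an orthogonal projection $\pi$ in $L^2_{1,loc}$ with $(I-\pi)\db\pi=0$ is the projection onto a saturated coherent subsheaf.

\begin{lemma}\label{blow}
Let $H_j=H_0e^{s_j}$ be equivalent to $H_0$, with $\|K_j\|_1$ bounded and $\int\vp|s_j|\to\infty$. Let $\ep_j\in(0,1]$. Along a subsequence, $\xi_j$ converges almost everywhere to an endomorphism $\xi$ with $|\xi|=1$ and constant eigenvalues $\lambda_1<\cdots<\lambda_l$. The eigenspaces of $\lambda_1,\dots,\lambda_\alpha$ span a saturated subsheaf $S_\alpha$, and
\begin{equation}\label{weight}
\lambda_l\deg E-\sum_{\alpha<l}(\lambda_{\alpha+1}-\lambda_\alpha)\deg S_\alpha\le\limsup_j\int\frac{\tr(K_js_j)}{(\ep_j^2+|s_j|^2)^{1/2}} .
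\end{equation}
The left side is at least $-|\mu|$.
\end{lemma}

\begin{proof}
By \eqref{poin} we may assume $|s_j|\to\infty$ almost everywhere. By \eqref{q} and \eqref{star} with $\ep=1$, we may assume $\xi_j\to\xi$ weakly in $L^2_{1,loc}$ and almost everywhere. Thus $|\xi|=1$.

Since $\Phi_w$ increases with $w$, lower semicontinuity bounds $\int\Phi_R[\xi](\db\xi)$ independently of $R$. As $R\to\infty$, $\Phi_R(x)$ tends to $\infty$ for $x\ge0$ and to $1/|x|$ for $x<0$. Hence $(\db\xi)_{ki}=0$ whenever $\xi_k\ge\xi_i$. In particular the real functions $\tr\xi^k$ are holomorphic, so the eigenvalues are constant. The projection $\pi_\alpha$ onto the first $\alpha$ eigenspaces is a polynomial in $\xi$. It satisfies $(I-\pi_\alpha)\db\pi_\alpha=0$, and
\[
\sum_{\xi_k<\xi_i}\frac{|(\db\xi)_{ki}|^2}{\xi_i-\xi_k}=\sum_{\alpha<l}(\lambda_{\alpha+1}-\lambda_\alpha)|\db\pi_\alpha|^2 .
\]
The integral of this expression is at most $\liminf\int q_{\ep_j}$. This follows from the second part of \eqref{q}, by lower semicontinuity for continuous weights below $\mathbf 1_{x\neq0}\Phi_R$. Now \eqref{star} and \eqref{CW} give \eqref{weight}.

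List the eigenvalues of $\xi$ with multiplicity as $\lambda_{(1)}\le\lambda_{(2)}\le\cdots$. By Lemma \ref{deg}(c), the left side of \eqref{weight} is at least $\sum\lambda_{(i)}\mu_{(i)}\ge-|\mu|$.
\end{proof}

Let $H$ be a finite metric equivalent to $H_0$, and let $\pi_a$ be the $H$-orthogonal projection onto $E_a$. Put $\Psi=\sum\mu_a(\pi_a-\pi_{a-1})$, so that $|\Psi|=|\mu|$. By \eqref{CW} and Lemma \ref{deg}(b),
\begin{equation}\label{lower}
|\mu|\,\|K_H\|_1\ge\int\tr(K_H\Psi)=|\mu|^2+\sum_{a<p}(\mu_a-\mu_{a+1})\|\db\pi_a\|_{L^2}^2 .
\end{equation}
Thus $\|K_H\|_1\ge|\mu|$. We now prove Theorem \ref{main}(i), which says that the flow attains this bound.

\begin{proposition}\label{AB}
Along the flow, $\|K_t\|_1$ decreases to $|\mu|$.
\end{proposition}

\begin{proof}
By \eqref{contr}, $|K_t|=\lim_{\tau\to0}d(H_t,H_{t+\tau})/\tau$ is a subsolution of the heat equation. So $\|K_t\|_1$ decreases to some $m\ge|\mu|$. We may assume $m>0$.

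\smallskip
\emph{Step 1.} We claim that
\begin{equation}\label{speed}
\int_Xd(H_t,H_{t+\tau})\ge m\tau\qquad\text{for all }t,\tau\ge0 .
\end{equation}
This is an analogue of a property of averaged non-expansive maps \cite{BBR}. For compact $X$, a related comparison of solutions appears in \cite{CLZZ}.

Put $J=K/\kappa$, so that $|J|\le1$. From $\dot K=-i\Lambda\db\pl_HK$ we obtain
\begin{gather}
\dot J=-i\Lambda\db\pl_HJ+O(|d\log\kappa|\,|\pl_HJ|),\label{Jeq}\\
(\pl_t-L)(\kappa-\kappa|J|^2)=2\kappa|\pl_HJ|^2 .\nonumber
\end{gather}
By \eqref{min}, the second equation gives $\int_1^\infty\!\int_X\kappa|\pl_HJ|^2<\infty$.

Fix $\tau$, and take coordinate balls $B\Subset B'$ with $\vp$ supported in $B$. For $T\ge1$ set
\begin{gather*}
a_T=\int_{T-1}^{T+\tau+1}\!\!\int_{B'}\kappa,\qquad e_T=\int_T^{T+\tau}\!\!\int_B\kappa|\pl_HJ|^2,\\
\Delta_T=\int\vp\Big(\int_T^{T+\tau}|K_t|\,dt-d(H_T,H_{T+\tau})\Big).
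\end{gather*}
Then $a_T\le C$ and $0\le\Delta_T\le Ca_T$. We show that $\Delta_T/a_T\to0$ along any sequence on which $e_T/a_T\to0$.

Translate time so that $T=0$. Along a subsequence, $\kappa/a_T$ converges smoothly on $\overline B\times[0,\tau]$ to a non-negative solution of the heat equation. By the strong maximum principle, there is $t_*\in[0,\tau]$ such that the limit vanishes for $t<t_*$ and is positive for $t>t_*$. The part of the time interval before $t_*+\delta$ contributes at most $(C\delta+o(1))a_T$ to $\Delta_T$. It therefore suffices to work on a fixed subinterval $I$ on which $\kappa\ge ca_T$. On $B\times I$ the metrics $H_t$ are uniformly comparable to each other, $|d\log\kappa|\le C$, and $\pl_HJ\to0$ in $L^2$.

For $t',t''\in I$ put $A=J_{t''}-J_{t'}$, and let $A^*$ be its $H_{t'}$-adjoint. The Chern connection evolves by $-\pl_HK$, so
\[
|\db A^*|=|\pl_{H_{t'}}A|\le C\Big(1+|\pl_HJ|(t')+|\pl_HJ|(t'')+\int_I|\pl_HJ|\,dt\Big).
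\]
Pair \eqref{Jeq} with $\vp A^*$, and integrate by parts:
\[
\int\vp|A|^2=\int_{t'}^{t''}\!\!\int\vp\tr(\dot JA^*)\le C\big(1+\|\db A^*\|_{L^2(B)}\big)\int_I\|\pl_HJ\|_{L^2(B)}\,dt .
\]
Hence $\int_{I\times I}\int\vp|J_{t''}-J_{t'}|^2\to0$.

At each point of $B$, compare $H_t$ with the reparametrized geodesic $H_{t'}\exp(-J_{t'}\int_{t'}^t\kappa)$. By Gronwall's inequality their distance is at most $Ca_T\int_I|J_t-J_{t'}|\,dt$. Their speeds are $\kappa(\tr J_t^2)^{1/2}$ and $\kappa(\tr J_{t'}^2)^{1/2}$. So the length of $H_t$ over $I$ exceeds the distance between its endpoints by at most $Ca_T\int_I|J_t-J_{t'}|^{1/2}dt$. Averaging over $t'$ and integrating against $\vp$ gives $\Delta_T/a_T\to0$.

It follows that for each $\delta>0$ there is $C_\delta$ with $\Delta_T\le\delta a_T+C_\delta e_T$ for all $T\geq1$. Integrate over $T\in[1,R]$, divide by $g(R)$, and let $R\to\infty$. Since $\int_1^\infty e_T\,dT<\infty$, Lemma \ref{ratio}(c) gives $\tau m-m(v)\le C\delta$ for the subsolution $v_t=d(H_t,H_{t+\tau})$. This proves \eqref{speed}.

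\smallskip
\emph{Step 2.} By Lemmas \ref{ratio}(c) and \ref{deg}(b) we may restart the flow at a later time. So assume $\|K_0\|_1\le m+\delta$ with $\delta=m/5$, and write $H_t=H_0e^{s_t}$. We claim that $\int\vp|s_T|\to\infty$.

The function $z_t=U_t-|s_t|$ is a non-negative controlled supersolution, by \eqref{contr}. It is non-decreasing in $t$, and $\int z_t\le\delta t$ by \eqref{speed}. Apply Lemma \ref{ratio} with $\chi=\vp$. Since $\sup\Gamma_{2T}\le2\sup\Gamma_T$, we obtain
\[
\int\vp z_T\le\frac1T\int_0^{2T}\!\!\int\vp z\le(4\delta+o(1))g(T),\qquad\int\vp U_T=\int|K_0|\Gamma_T\ge(m-o(1))g(T).
\]
Subtracting proves the claim.

\smallskip
\emph{Step 3.} For each large $T$, use \eqref{speed} to choose $\ep\in(0,1]$ with $\int(w_\ep(T)-\ep)\ge mT-1$. We have $\pl_tw_\ep=-\tr(K_ts_t)/w_\ep$, and the times before $\sqrt T$ contribute $O(\sqrt T)$. So there is $t\in[\sqrt T,T]$ with
\[
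\int\tr(K_ts_t)/w_\ep\le-m+o(1).
\]
By Step 2, Lemma \ref{blow} applies along these times. It gives $-|\mu|\le-m$.
\end{proof}

\begin{lemma}\label{struct}
Let $t_j\to\infty$, and mark objects at time $t_j$ by an index $j$. There are smooth functions $\rho_j\ge0$ with $\int\rho_j=1$, locally bounded uniformly in $j$, such that
\[
\|K_j-\rho_j\Psi_j\|_1\to0\qquad\text{and}\qquad\|\db\pi_{a,j}\|_{L^2}\to0\quad\text{for all }a.
\]
If $|\mu|\ne0$, then $\rho_j\to1/\Vol(X)$ as distributions.
\end{lemma}

\begin{proof}
If $|\mu|=0$, take $\rho_j=\vp$. Otherwise \eqref{lower} and Proposition \ref{AB} give
\[
\int|K_j|\,\Big|\frac{K_j}{|K_j|}-\frac{\Psi_j}{|\mu|}\Big|^2\le2\|K_j\|_1-2|\mu|\to0 .
\]
By the Cauchy-Schwarz inequality we can take for $\rho_j$ a smoothing of $|K_j|/\|K_j\|_1$. In both cases $\int\tr(\pi_{a,j}K_j)\to\deg E_a$, so $\|\db\pi_{a,j}\|_{L^2}\to0$ by \eqref{CW}.

The heat kernel of a parabolic manifold with invariant measure $dV$ tends to $1/\Vol(X)$ as $t\to\infty$ \cite{Pi}. In the K\"ahler case this follows from the spectral theorem. So $e^{tL^*}\chi\to\int\chi/\Vol(X)$ boundedly, and $e^{(t-T)L}|K_T|\to\|K_T\|_1/\Vol(X)$ as distributions. This function differs from $|K_t|$ by at most $\|K_T\|_1-|\mu|$ in $L^1$. Let $T\to\infty$.
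\end{proof}

We put $v_j=L^{-1}(\vp-\rho_j)$. These functions are smooth, and they are bounded in $C^{1,\alpha}_{loc}$. Multiplying a metric by $e^{-cv_j}$ adds $c(\vp-\rho_j)I$ to its mean curvature. We use this to recover the curvature which, in infinite volume, escapes to infinity.

\begin{proposition}\label{stable}
Let $Q$ be a finite stable bundle of slope $\mu$ over a parabolic manifold.
\begin{enumerate}
\item[(a)] $Q$ has an equivalent smooth metric $\bar H$ with $K_{\bar H}=\mu\vp I$.
\item[(b)] Let $H_j$ be equivalent metrics with $\|K_j-\mu\vp I\|_1\to0$. Then there are constants $c_j>0$ such that, writing $c_jH_j=\bar He^{s_j}$, we have $\xi_j\to0$ in $L^2_{1,loc}$ and $s_j$ is bounded in $L^1_{loc}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Run the flow on $Q$ and put $H_j=c_je^{-\mu v_j}H_{t_j}=H_0e^{s_j}$. By continuity we can choose $c_j$ so that $\int\vp\tr\xi_j=0$. By Lemma \ref{struct}, $K_j$ is locally bounded and tends to $\mu\vp I$ in $L^1$.

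Suppose $\int\vp|s_j|\to\infty$, and apply Lemma \ref{blow} with $\ep_j=1$. The right side of \eqref{weight} is zero. Since $\tr\xi=0$ and $|\xi|=1$, there are at least two eigenvalues. Stability then makes the left side strictly greater than $\mu\tr\xi=0$, which is impossible.

So, along a subsequence, $s_j$ is bounded in $L^1_{loc}$ by \eqref{poin}. It is then locally bounded by \eqref{Lw} and the mean value inequality. Lemma \ref{local} gives a limit $\bar H$ with $K_{\bar H}=\mu\vp I$, which is smooth by elliptic regularity. Passing to the limit in $w\le G(\vp w+|K_0|+|K_j|)$ shows that $\bar H$ is equivalent to $H_0$.

(b) Choose $c_j$ so that $\int\vp\tr\xi_j=0$. By \eqref{q} and \eqref{star} with $H'=\bar H$, we have $\|\db\xi_j\|_{L^2}\to0$. Any limit $\xi$ is holomorphic and self-adjoint, hence parallel. Its eigenbundles have slope $\mu$, so $\xi$ is scalar by stability, and zero by the normalization. Thus $s_j\to0$ locally in measure, and \eqref{poin} bounds $s_j$ in $L^1_{loc}$.
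\end{proof}

\section{Construction of an isomorphism}

In this section we work on $Y=X\setminus Z$, with $\supp\vp\subset Y$. Here all the $E_a/E_b$ are finite bundles. A saturated subsheaf of $E|_Y$ extends across $Z$, by Levi's extension theorem applied to its Pl\"ucker coordinates. So each $Q_a$ is stable on $Y$.

\begin{lemma}\label{mor}
Let $A$ and $B$ be finite bundles on $Y$.
\begin{enumerate}
\item[(a)] Let $G'$ be the operator of a bump function $\vp'$ supported in $\{\vp>0\}$. Every $f\in\Mor(A,B)$ satisfies
\[
\log|f|^2\le\log\int\vp|f|^2+C+G'(|K_A|+|K_B|),
\]
where $C$ depends on the bundles only through bounds for $|K_A|$ and $|K_B|$ on $\supp\vp$. In particular $\Mor(A,B)$ is finite dimensional.
\item[(b)] If $A$ and $B$ are stable and $\mu(A)\ge\mu(B)$, then a non-zero morphism $A\to B$ is an isomorphism, and its inverse is a morphism.
\end{enumerate}
\end{lemma}

\begin{proof}
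The Bochner formula gives
\begin{equation}\label{boch}
L\log|f|^2\ge-|K_A|-\lambda_{\max}(K_B).
\end{equation}
By the mean value inequality, $|f|^2\le C\int\vp|f|^2$ on $\supp\vp'$. Lemma \ref{pot}(b) now gives the estimate in (a), and Montel's theorem gives finite dimensionality.

For (b), let $B'$ be the saturation of the image. Stability and Lemma \ref{deg}(a) give $\mu(A)\le\mu(A/\ker f)\le\mu(B')\le\mu(B)$. All of these are equalities. So $\ker f=0$ and $B'=B$, and the equality case of Lemma \ref{deg}(a) applies.
\end{proof}

\begin{proposition}\label{cover}
There is a finite bundle $P$ on $Y$ such that, for every $a$, some morphism $P\to Q_a$ is surjective and every morphism $P\to Q_a$ lifts to a morphism $P\to E_a$. Consequently
\begin{equation}\label{dim}
\dim\Mor(P,E_a)=\sum_{b\le a}\dim\Mor(P,Q_b).
\end{equation}
Moreover $P$ is a subbundle, with the induced metric, of a direct sum of bundles $E_a/E_b$.
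\end{proposition}

\begin{proof}
Start with $P=\bigoplus Q_a$. Let $f:P\to E_a/E_b$ be a morphism, with $0<b<a$, which does not lift to a morphism into $E_a/E_{b-1}$. Consider the fiber product
\[
P'=\ker\big(P\oplus E_a/E_{b-1}\to E_a/E_b\big),\qquad0\to Q_b\to P'\to P\to0 .
\]
The natural isomorphism from $(P\oplus E_a/E_{b-1})/P'$ to $E_a/E_b$ has norm at most $1+|f|$. By Lemma \ref{deg}(a) this quotient has finite degree, so $P'$ is finite. By construction the pull-back of $f$ to $P'$ lifts.

The projection $P'\to P$ has a smooth right inverse of norm at most $1+|f|$. Hence a morphism on $P'$ which vanishes on $Q_b$ descends to a morphism on $P$. We claim that
\begin{equation}\label{same}
\Mor(P',Q_c)=\Mor(P,Q_c)\qquad\text{for all }c\ge a .
\end{equation}
If not, some morphism $P'\to Q_c$ is non-zero on $Q_b$. Since $\mu_b\ge\mu_c$, it restricts to an isomorphism on $Q_b$ by Lemma \ref{mor}(b). So there is a morphism $r:P'\to Q_b$ which is the identity on $Q_b$. Then $I-r$ descends to a morphism $P\to P'$ which splits the sequence. This lifts $f$, a contradiction.

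Now treat $a=p,p-1,\dots,1$ in that order. At stage $a$, take a basis of $\Mor(P,Q_a)$. Lift its members to $E_a$ one step of the filtration at a time, replacing $P$ by $P'$ whenever a lift is missing. This takes finitely many steps. By \eqref{same} no new morphisms to $Q_c$ with $c\ge a$ are created. So the lifting property is achieved for $a$ and preserved for $c>a$. Surjections onto the $Q_c$ persist because $P'\to P$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Write $H_j=H_{t_j}$. We pass to subsequences freely. In particular we assume $v_j\to v$ in $C^1_{loc}$.

\smallskip
\emph{Step 1: convergence in measure.} Let $H_j^a$ be the metric induced on $Q_a$, which is equivalent to the one induced by $H_0$. By Lemma \ref{struct} and the Gauss-Codazzi equations, its mean curvature differs from $\mu_a\rho_jI$ by a term tending to zero in $L^1$. So Proposition \ref{stable} applies to $e^{-\mu_av_j}H_j^a$. It provides a metric $\bar H^a$, constants $c_j^a$, and endomorphisms $s_j^a$ and $\xi_j^a$. Define metrics on $Gr(E)$ by
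\[
H_j^\flat=\bigoplus_ac_j^aH_j^a,\qquad H_\infty=\bigoplus_aH_\infty^a,\qquad H^a_\infty=e^{\mu_av}\bar H^a .
\]
We may assume $H_j^\flat\to H_\infty$ almost everywhere. By Lemma \ref{struct}, $H^a_\infty$ has mean curvature $\mu_a(\vp-Lv)I=\mu_aI/\Vol(X)$, and it is smooth.

Let $\sigma_j:(E,H_j)\to(Gr(E),H_j^\flat)$ be the isometry given by the orthogonal splitting of \eqref{HNS}, followed by multiplication by $(c_j^a)^{-1/2}$ on $Q_a$. It carries $\db_E$ to $\db+\beta_j$, where $\db$ is the holomorphic structure of $Gr(E)$. By Lemma \ref{struct}, $\beta_j\to0$ in $L^2(H_j^\flat)$.

Choose a cut-off function $\psi$ which equals $1$ near $0$ and vanishes on $[\frac12,\infty)$, and put $\psi_j=\psi(\sum_a|\xi_j^a|^2)$. Then $\psi_j\to1$ in $L^2_{1,loc}$ and almost everywhere. On $\supp\psi_j$ we have $|s_j^a|\le1$, so there $H_j^\flat$ and $H_\infty$ are locally uniformly comparable.

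\smallskip
\emph{Step 2: limits of morphisms.} Let $f_j\in\Mor(P,E)$ satisfy $\int\vp|f_j|^2_{H_j}=1$. By Lemma \ref{mor}(a), $|f_j|_{H_j}$ is locally bounded on $Y$, uniformly in $j$. So $\psi_j\sigma_jf_j$ is locally bounded for $H_\infty$, and
\[
\db(\psi_j\sigma_jf_j)=(\db\psi_j-\psi_j\beta_j)\sigma_jf_j\longrightarrow0\quad\text{in }L^2_{loc}.
\]
By ellipticity, a subsequence of $\sigma_jf_j$ converges almost everywhere to a holomorphic map $f_\infty:P\to Gr(E)$.

We claim that each component of $f_\infty$ lies in $\Mor(P,Q_a)$. Let $\bar f_j$ be the composition of $f_j$ with $E\to E/E_{a-1}$. By Lemma \ref{struct}, the largest eigenvalue of the mean curvature of $E/E_{a-1}$ is at most $\mu_a\rho_j+\eta_j$, where $\|\eta_j\|_1\to0$. Put $u_j=\log|\bar f_j|_{H_j}^2-\mu_av_j$, ignoring the trivial case $\bar f_j=0$. This function is dominated and uniformly bounded above on $\supp\vp$. By \eqref{boch},
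\[
Lu_j\ge-|K_P|-\mu_a\vp-\eta_j .
\]
Lemma \ref{pot}(b) gives $u_j\le G(C\vp+|K_P|+\eta_j)$. In the limit, the $Q_a$-component $f$ of $f_\infty$ satisfies $\log|f|^2_{\bar H^a}\le G(C\vp+|K_P|)$. This proves the claim.

\smallskip
\emph{Step 3: counting dimensions.} Let $f_j^1,\dots,f_j^N$ be a basis of $\Mor(P,E)$ which is orthonormal for $\int\vp\langle\cdot,\cdot\rangle_{H_j}$. Choose it so that its first $N_a$ members span $\Mor(P,E_a)$, for each $a$. By bounded convergence, the limits $f^i_\infty$ are orthonormal for $H_\infty$. The first $N_a$ of them lie in $\bigoplus_{b\le a}\Mor(P,Q_b)$, and by \eqref{dim} they form a basis of that space. So the $Q_a$-components of the $f_\infty^i$ with $N_{a-1}<i\le N_a$ span $\Mor(P,Q_a)$. By Proposition \ref{cover} they generate $Q_a$ at every point of $Y$.

For these $i$, the $Q_a$-component of $\sigma_jf_j^i$ itself lies in the finite dimensional space $\Mor(P,Q_a)$. It therefore converges in $C^\infty_{loc}$.

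\smallskip
\emph{Step 4: smooth convergence.} Fix $y\in Y$. For each $a$ choose $\rk Q_a$ pairs $(i,\zeta)$, where $N_{a-1}<i\le N_a$ and $\zeta$ is a holomorphic section of $P$ near $y$. Choose them so that the $Q_a$-components of the $f^i_\infty(\zeta)$ form a frame of $Q_a$ near $y$. For large $j$, all the sections $f_j^i(\zeta)$ together form a holomorphic frame $e_j$ of $E$, adapted to \eqref{HNS}, over a fixed ball about $y$.

Let $h_j$ be the matrix of $H_j$ in this frame. By Step 2, $h_j\le C$. Since the induced frames of the $Q_a$ converge after rescaling,
\[
|\log\det h_j|\le C\Big(1+\sum_a|s_j^a|\Big),
\]
and this is bounded in $L^1$. Also $L\log\det h_j=-\tr K_j$ is bounded. So $\log\det h_j$ is bounded on a smaller ball, and there $C^{-1}\le h_j\le C$. As $|K_t|$ is locally bounded, the same holds for $H_t$ in the frame $e_j$ when $|t-t_j|\le1$. By Lemma \ref{local}, all derivatives of $h_j$ are bounded.

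Both $H_j^\flat$ and $\sigma_je_j$ are obtained from $h_j$ and the convergent frames of the $Q_a$ by the Gram-Schmidt process. So they too are bounded in $C^\infty$, and their almost everywhere convergence is smooth. The limit of $\sigma_je_j$ is a holomorphic frame of $Gr(E)$, and $(\db+\beta_j)\sigma_je_j=0$. Hence
\[
\beta_j\to0\quad\text{and}\quad H_j^\flat\to H_\infty\qquad\text{in }C^\infty_{loc}(Y).
\]
The unitary isomorphisms $(H_\infty^{-1}H_j^\flat)^{1/2}\sigma_j$ therefore carry $A_{t_j}$ to a sequence converging to $A_\infty$.

It remains to see that $H_\infty$ does not depend on the subsequence when the volume is finite. This is clear if $|\mu|=0$. Otherwise the probability measures $\rho_jdV$ converge to $dV/\Vol(X)$ against all bounded continuous functions, and in particular against $G^*\chi$. We can thus pass to the limit in $v_j=G(\vp v_j-\vp+\rho_j)$. This gives $v=L^{-1}(\vp-1/\Vol(X))$.
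\end{proof}

\section{The singular set}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
It suffices to consider a sequence $t_j$ as in Section 4. Write $F_j$ for the curvature, and fix $x\in Z$ and a small coordinate ball $U$ about $x$. We shrink $U$ when necessary.

\smallskip
\emph{The curvature blows up at $x$.} Some $E_a$ is not a subbundle at $x$. So a local generator $\zeta$ of $\det E_a\subset\bigwedge^{\rk E_a}E$ vanishes at $x$, and its zero set has codimension at least two. Suppose $|F_j|\le C$ on $U$. Then $\log|\zeta|^2_{H_j}+C'|z|^2$ is plurisubharmonic, with Lelong number at least $1$ at $x$. So its Laplacian has mass at least $cr^{2n-2}$ on $B_r(x)$. On the other hand this Laplacian puts no mass on the zero set of $\zeta$, and elsewhere it is $|\db\pi_{a,j}|^2+O(1)$. Lemma \ref{struct} gives $cr^{2n-2}\le Cr^{2n}$, which is false for small $r$.

\smallskip
\emph{The energy is bounded near $x$.} We compare $H_j$ with a quotient metric. By Proposition \ref{cover}, $P$ is a quotient of a subbundle of some $E^{\oplus k}|_Y$. This subbundle extends coherently across $Z$. So finitely many bounded holomorphic sections $\zeta_l$ generate $P$ on $U\setminus Z$.

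The sections $f_j^i(\zeta_l)$ of $E$ extend over $U$ by Hartogs' theorem. By Lemma \ref{mor}(a), the positive parts of the logarithms of their $H_j$-norms are bounded in $L^1(U)$. By \eqref{boch} and the mean value inequality, the norms are then uniformly bounded. Add to these sections a sufficiently small multiple of a frame of $E$. We obtain surjections $\mathcal O_U^{N'}\to E$, and their quotient metrics $H_j'$ are smooth and satisfy $H_j\le CH_j'$.

The function $\log\det(H_0^{-1}H_j)$ is locally bounded up to an additive constant, by Lemma \ref{pot}(c) and interior estimates. So $\det E$ has a holomorphic frame whose $H_j$-norm is bounded above and below. Let $\Delta_{I}$ be the maximal minors of the surjection, written in this frame, and put $u=\log\sum|\Delta_I|^2-C$, with $C$ so large that $u\le-1$. We suppress the index $j$.

The function $u$ is smooth and plurisubharmonic. On compact subsets of $U\setminus Z$ it is bounded below by Step 4, and hence bounded in $C^\infty$. It is therefore bounded in $L^2_{loc}(U)$. Write $H_j=H'_je^s$. Since $e^s\le C$ and $\det e^s\ge ce^u$, we have $|s|\le C|u|$. The curvature $F'$ of $H'_j$ is Griffiths semi-positive, with $i\tr F'=i\pl\db u$. Its Segre form $c_1^2-c_2$ is non-negative, so
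\begin{equation}\label{model}
|F'|\le CLu,\qquad\tr(F'\wedge F')\wedge\omega^{n-2}\le(i\pl\db u)^2\wedge\omega^{n-2}.
\end{equation}

We claim that $(i\pl\db u)^2$ and $|u|\,Lu$ have uniformly bounded mass near $x$. This is a case of the Oka inequality of Forn\ae ss and Sibony \cite{FS}, and we recall the argument. Choose coordinates in which $x$ is an isolated point of the intersection of $Z$ with each coordinate $2$-plane. Write $z=(z',z'')$, with $z'$ in one such plane. Take cut-off functions $\chi(z')$ and $\theta(z'')$, equal to $1$ near $0$, such that $\supp d\chi\times\supp\theta$ misses $Z$. For $\Omega=\chi\theta(1+|z'|^2)(i\pl\db|z''|^2)^{n-2}$, Stokes' theorem gives
\[
\int(i\pl\db u)^2\wedge\Omega+\int|u|\,i\pl\db u\wedge i\pl\db\Omega=0 .
\]
The terms containing derivatives of $\chi$ are bounded, and the remaining terms are non-negative. Summing over the coordinate planes proves the claim.

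The Bott-Chern formula along $H'_je^{\theta s}$ (see \cite{D1,Si}) can be written as
\begin{gather*}
\tr(F_j\wedge F_j)-\tr(F'\wedge F')=2\db\pl R,\\
R=\tr(sF')-\int_0^1\tr\big(\db s\wedge e^{-\theta s}\pl_{H'}e^{\theta s}\big)\,d\theta .
\end{gather*}
Here $|R|\le C(|s||F'|+\Phi_1[s](\db s))$. Integrating \eqref{basic} against a cut-off function bounds the local integral of the second term by $C\int(|s|^2+|s|+|s||F'|)$. So $R$ is bounded in $L^1$ near $x$, by \eqref{model} and the claim. The energy bound now follows from \eqref{model} on integrating the pointwise identity
\begin{equation}\label{HR}
|F_j|^2dV=|K_j|^2dV+\tr(F_j\wedge F_j)\wedge\frac{\omega^{n-2}}{(n-2)!}
\end{equation}
against a cut-off function.

\smallskip
\emph{The multiplicities.} Let $\omega$ be K\"ahler. With the energy bound in hand, we can use the slicing method of \cite{SW}. Let $Z'\subset Z$ be an analytic set of codimension at least three in $X$, outside which $Z$ is smooth of codimension two and the reflexive sheaves $E_a$ and $Q_a^{**}$ are locally free. A Hermitian-Einstein metric with locally square integrable curvature is smooth wherever its reflexive extension is locally free \cite[Theorem 2]{BS}. So $H_\infty$ is smooth on $X\setminus Z'$.

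Any weak limit $\Theta$ of $\tr(F_j\wedge F_j)$ is a closed current of order zero and dimension $2n-4$. Such a current has no mass on sets of $\mathcal H^{2n-4}$-measure zero. If it is supported on a connected submanifold of dimension $2n-4$, it is a constant multiple of that submanifold \cite[Chapter 4]{Fe}. Hence
\[
\Theta=\tr(F_{A_\infty}\wedge F_{A_\infty})+8\pi^2\sum_Wc_W[W].
\]

To find $c_W$, work near a point of $W\setminus Z'$. Interpolate between $A_{t_j}$, near $W$, and $\sigma_j^*A_\infty$, outside a fixed tube about $W$. By (ii) this does not change the limit $\Theta$. Integrating over transverse discs in $\mathbf C^2$, we see that $c_W$ is the relative characteristic number $ch_2(Gr(E)^{**})-ch_2(E)$, with the two bundles identified on the boundary by a smooth splitting of \eqref{HNS}.

This relative class is the sum over $a$ of the classes of the complexes $E_{a-1}\to E_a\to Q_a^{**}$. These are locally free resolutions of $Q_a^{**}/Q_a$. The $ch_2$ of such a resolution is the length of the sheaf it resolves on the disc, by additivity and the case of the Koszul complex \cite{AH}. So $c_W=m_W$, and \eqref{HR} completes the proof.
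\end{proof}

In particular, $Z$ does not depend on the choice of \eqref{HNS}. We finish with the application to singular K\"ahler metrics.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\omega_M$ be a K\"ahler form on $M$. On a compact K\"ahler manifold, non-pluripolar products have finite mass and are closed \cite[\S1]{BEGZ}. So $\int_XT^n$ and $\int_X\omega_M\wedge T^{n-1}$ are finite, and $H_0$ has integrable mean curvature. The formula for $\deg S$ follows from \eqref{CW}, because $\nu^*H_0$ is smooth on $S'$.

Choose $\psi\le0$, smooth on $X$ and tending to $-\infty$ along $D$, with $i\pl\db\psi\ge-\omega_M$ on $M$. Let $\theta$ be smooth, convex and non-decreasing, with $\theta=0$ on $(-\infty,-1]$ and $\theta(0)=1$. The functions $\eta_k=\theta(\psi/k)$ have compact support in $X$, tend to $1$ locally uniformly, and satisfy
\[
\int|\pl\eta_k|^2=-\int\eta_kL\eta_k\le\frac Ck\int_X\omega_M\wedge T^{n-1}.
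\]
So compact sets have zero capacity, which means that $X$ is parabolic \cite{Gr}.

It remains to show that a saturated subsheaf $S\subset E|_X$ of finite degree extends over $M$. For large $C$, the form $B=C\omega_M-i\tr F_S$ defines a closed positive current on $X$. Its trace with respect to any metric bounds $|\db\pi|^2$, and $\int_XB\wedge T^{n-1}<\infty$.

Write $T=\alpha+i\pl\db\gamma$ with $\alpha$ smooth. Since $T$ has positive non-pluripolar mass, there is $\gamma'\le\gamma$ such that $\alpha+i\pl\db\gamma'$ is a K\"ahler current \cite[Proposition 3.6]{DX}. After adding a small multiple of $\psi$, we have $\alpha+i\pl\db\gamma'\ge c\,\omega_M$ and $\gamma'-\gamma\to-\infty$ along $D$. Then $\gamma_k=\max(\gamma',\gamma-k)$ is locally bounded on $X$, and it equals $\gamma-k$ outside a compact subset of $X$. Plurifine locality and Stokes' theorem give
\[
c^{n-1}\int_{\{\gamma'>\gamma-k\}}B\wedge\omega_M^{n-1}\le\int_XB\wedge(\alpha+i\pl\db\gamma_k)^{n-1}=\int_XB\wedge T^{n-1}.
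\]
Letting $k\to\infty$, we find that $\db\pi$ is square integrable for $\omega_M$. As $\pi$ is bounded, it lies in $L^2_1(M)$. The regularity theorem of \cite{UY} then extends $S$ over $M$.
\end{proof}

\end{document}
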